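# Sharp dimension estimates under nonnegative Ricci curvature and on Ricci shrinkers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yau asked whether, among complete manifolds with nonnegative Ricci curvature, Euclidean space carries the most harmonic functions of a given polynomial growth. We prove that it does at the level of generating series, with no assumption on volume growth or tangent cones. In each single degree $d$ this gives the Euclidean bound up to a factor $3\sqrt{\min\{d,n-1\}}$. We also prove the corresponding sharp inequalities for ancient solutions of the heat equation, for holomorphic functions, and for the spectrum of an arbitrary Ricci shrinker.

**Contents.** 1. Introduction. 2. Gaussian integrals and the heat semigroup. 3. Dimension estimates. 4. Heat trace of Ricci shrinkers.

## 1. Introduction

Let $(M^n,g)$, $n\ge 2$, be a connected, complete, non-compact Riemannian manifold. Fix $o\in M$ and write $r=\operatorname{dist}(o,\cdot)$. A function $u$ has *order at most* $d\ge0$ if $|u|\le C(1+r)^d$ for some $C$. The harmonic functions of order at most $d$ form a vector space $\mathcal H_d(M)$. On $\mathbb R^n$ they are polynomials, and
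$$\sum_{d=0}^\infty \dim\mathcal H_d(\mathbb R^n)\,q^d=\frac{1+q}{(1-q)^n},\qquad 0<q<1. \tag{1.1}$$

Yau [Y] asked whether $Ric\ge0$ forces $\mathcal H_d(M)$ to be finite dimensional, and whether its dimension is at most the Euclidean one. Colding–Minicozzi [CM1] answered the first question. The bound $C(n)d^{n-1}$, with the correct power but a non-sharp constant, is due to Colding–Minicozzi [CM2] and Li [L].

Much less is known about the second question. Li–Tam [LT] proved the Euclidean bound for $d=1$, and Donnelly [D] showed that it can fail for non-integer $d$. For large $d$, Li–Wang [LW1] proved
$$\liminf_{d\to\infty} d^{1-n}\dim\mathcal H_d(M)\le \frac{2\mathbf A}{(n-1)!}$$
under nonnegative *sectional* curvature, where $\mathbf A\le1$ is the asymptotic volume ratio. Huang [H] obtained the exact asymptotics under $Ric\ge 0$ when $\mathbf A>0$ and the tangent cone at infinity is unique.

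Our main result is a sharp inequality which involves all orders at once and needs only $Ric\ge0$.

**Theorem 1.1.** *Suppose $Ric\ge0$. If $u_1,\dots,u_N$ are linearly independent harmonic functions and $u_i$ has order at most $d_i\in[0,\infty)$, then for every $q\in(0,1)$,*
$$\sum_{i=1}^N q^{d_i}\le\frac{1+q}{(1-q)^{n-1}}. \tag{1.2}$$
*In particular,*
$$\sum_{d=0}^\infty\dim\mathcal H_d(M)\,q^d\le\sum_{d=0}^\infty\dim\mathcal H_d(\mathbb R^n)\,q^d. \tag{1.3}$$

Letting $q\to0$ recovers the Liouville theorem for sublinear growth and the theorem of Li–Tam. Other choices of $q$ give the following.

**Corollary 1.2.** *Suppose $Ric\ge0$. For every integer $d\ge1$,*
$$\dim\mathcal H_d(M)\le 3\sqrt{\min\{d,n-1\}}\;\dim\mathcal H_d(\mathbb R^n).$$
*Moreover, $\displaystyle\liminf_{d\to\infty}d^{1-n}\dim\mathcal H_d(M)\le \frac{2}{(n-1)!}$.*

Thus Yau's comparison holds in the Abel mean. We do not prove it for a single degree without the above factor. Also, our asymptotic bound does not contain $\mathbf A$, so [CM2, LW1, H] give more for large $d$ when $\mathbf A$ is small or their extra hypotheses hold. We know of no earlier general bound within a factor polynomial in $n$ of the Euclidean one.

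The closest precedent for (1.2) is the heat trace comparison of Bérard–Gallot [BG] on closed manifolds. By subordination, it gives (1.2) on exact cones. Theorem 1.1 uses no cone structure and includes the collapsed case.

Next we consider solutions of the heat equation on $M\times(-\infty,0]$. Such a solution has order at most $d$ if $|u(x,t)|\le C(1+r(x)+\sqrt{|t|})^d$. After work of Lin–Zhang [LZ], Colding–Minicozzi [CM3] bounded the dimension of the space of these solutions by $C(n)d^n$.

**Theorem 1.3.** *Suppose $Ric\ge0$. If $u_1,\dots,u_N$ are linearly independent ancient solutions of the heat equation of orders at most $d_1,\dots,d_N$, then $\sum_i q^{d_i}\le(1-q)^{-n}$ for every $q\in(0,1)$.*

For holomorphic functions, the Euclidean dimension bound is known under nonnegative bisectional curvature (Ni [N], Chen–Fu–Yin–Zhu [CFYZ]) and under nonnegative holomorphic sectional curvature (Liu [Liu]). For the series, Ricci curvature suffices.

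**Theorem 1.4.** *Suppose $M$ is Kähler of complex dimension $m$ and $Ric\ge0$. If $F_1,\dots,F_N$ are linearly independent holomorphic functions of orders at most $d_1,\dots,d_N$, then $\sum_i q^{d_i}\le(1-q)^{-m}$ for every $q\in(0,1)$.*

Both bounds are attained in the limit $N\to\infty$ by homogeneous polynomials on Euclidean space.

Our method comes from Ricci shrinkers. These are complete manifolds $(M^n,g,f)$, compact or not, with $Ric+\operatorname{Hess}f=\frac12g$. Writing $R$ for the scalar curvature, we normalize $f$ so that
$$R+\Delta f=\frac n2,\qquad R+|\nabla f|^2=f,\qquad e^{\boldsymbol\mu}=\int(4\pi)^{-\frac n2}e^{-f}dV. \tag{1.4}$$
J. Wang and Y. Wang [WW] proved $\mathbf A\le e^{\boldsymbol\mu}$ by varying the width of the Gaussian weight. They showed that
$$h(\tau)=\int(4\pi\tau)^{-\frac n2}e^{-f/\tau}dV \tag{1.5}$$
decreases for $\tau\ge1$. We observe that the same comparison of $h(\tau)$ with $h(1)$ controls the whole spectrum of $\Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle$.

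**Theorem 1.5.** *On any Ricci shrinker, the eigenvalues $0=\lambda_0<\lambda_1\le\cdots$ of $-\Delta_f$ on $L^2(e^{-f}dV)$ satisfy*
$$\sum_{i\ge0} e^{-\lambda_it}\le(1-e^{-t/2})^{-n},\qquad t>0.$$
*Equality holds for some $t$ if and only if the shrinker is the Gaussian soliton.*

No curvature or entropy bound is assumed. Milman [M] proved such comparisons for strongly log-concave measures on $\mathbb R^n$. He also noted that the comparison of individual eigenvalues fails on round spheres.

In Theorem 1.5 the trace is bounded by its Gaussian value times $h(\tau)/h(1)$, where $\tau=\frac{1+q}{1-q}$ and $q=e^{-t/2}$. When $Ric\ge0$, we let the heat kernel play the role of $e^{-f}$, and the same ratio bounds a Hilbert–Schmidt norm. This is the main step toward Theorem 1.1.

## 2. Gaussian integrals and the heat semigroup

In Sections 2 and 3 we assume $Ric\ge0$. Let $P_t=e^{t\Delta}$, let $H_t(x,y)$ be its kernel, and let $\nu_t$ be the probability measure $H_t(o,\cdot)\,dV$. The analogue of (1.5) is
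$$h_b(\tau)=\tau^{-\frac n2}\int\exp\Big(\big(1-\tfrac1\tau\big)\frac{r^2}{4b}\Big)\,d\nu_b .$$

**Lemma 2.1.** *For $b>0$ and $\tau\ge1$, we have $h_b(\tau)\le h_b(1)=1$. Equivalently,*
$$\int e^{r^2/4c}\,d\nu_b\le(1-b/c)^{-\frac n2}\qquad\text{for } c>b. \tag{2.1}$$

*Proof.* Since $\Delta r^2\le2n$ weakly, the function
$$w=(1-t/c)^{-\frac n2}e^{r^2/4(c-t)}$$
is a positive weak supersolution of the heat equation for $0\le t<c$. Comparison with the Dirichlet heat kernels of an exhaustion gives $P_b(w(\cdot,0))(o)\le w(o,b)$. This is (2.1). Taking $1/\tau=1-b/c$ gives the first form. ∎

By (2.1), for every $d\ge0$,
$$\int(1+r)^{2d}d\nu_t\le C(n,d)\,t^d\qquad\text{for } t\ge1. \tag{2.2}$$
The barrier $w$ also gives the usual maximum principle: a continuous weak subsolution $Q$ of polynomial growth satisfies $Q(\cdot,t)\le P_tQ(\cdot,0)$. We use two further standard facts. If $\phi$ is smooth and $\phi,\nabla\phi,\Delta\phi$ are bounded, then $|\nabla P_t\phi|\le\sup|\nabla\phi|$ and $\Delta P_t\phi=P_t\Delta\phi$.

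The next lemma is a linearized form of an inequality of Bakry–Ledoux [BL].

**Lemma 2.2.** *Let $\phi$ be as above with $\inf\phi>0$. Let $\alpha,\eta>0$ and $U=P_\alpha\phi$. Then*
$$P_\alpha\Big(\frac{|\nabla\phi|^2}{\phi}\Big)+(\eta^2-1)\Delta U\ \ge\ \eta^2\frac{|\nabla U|^2}{U}-\frac{n(\eta-1)^2}{2\alpha}U. \tag{2.3}$$

*Proof.* Set $G=P_s\phi$ and $w=|\nabla G|^2/G-\Delta G=-G\Delta\log G$. By the Bochner formula,
$$(\partial_s-\Delta)w=-2G\big(|\operatorname{Hess}\log G|^2+Ric(\nabla\log G,\nabla\log G)\big)\le-\frac{2w^2}{nG}.$$
With $\zeta=1+(\eta-1)s/\alpha$, we get
$$(\partial_s-\Delta)(\zeta^2w)\le2\zeta'\zeta w-\frac{2\zeta^2w^2}{nG}\le\frac n2(\zeta')^2G .$$
So $Q=\zeta^2w-\frac n2(\zeta')^2sG$ is a bounded subsolution on $[0,\alpha]$. The inequality $Q(\cdot,\alpha)\le P_\alpha Q(\cdot,0)$ is (2.3). ∎

From this we derive a Harnack inequality which is an equality for suitable Gaussians on $\mathbb R^n$. The interpolation follows F.-Y. Wang [W], and the use of two different times follows Bakry–Bolley–Gentil [BBG].

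**Proposition 2.3.** *For $a,b>0$, $x\in M$ and measurable $F\ge0$,*
$$(P_aF(x))^2\le\Big(\frac{(a+b)^2}{a(a+2b)}\Big)^{\frac n2}\exp\Big(\frac{r(x)^2}{2(a+2b)}\Big)\int F^2d\nu_{a+b}. \tag{2.4}$$

*Proof.* By approximation and Fatou's lemma, we may assume $F=\varepsilon+F_0$ with $\varepsilon>0$ and $0\le F_0\in C_c^\infty(M)$. Let $c=\frac{a(a+2b)}{2b}>a$. For $0\le s\le a$, set
$$\eta(s)=\frac c{c-s},\qquad \alpha(s)=\int_0^s\frac{1+\eta^2}2=\frac{s(2c-s)}{2(c-s)} .$$
Then $\int_0^a\eta^2=a+2b$ and $\alpha(a)=a+b$. Let $\gamma:[0,a]\to M$ be a minimizing geodesic from $x$ to $o$, parametrized with speed $|\dot\gamma|=\eta^2r(x)/(a+2b)$.

Put $u=P_{a-s}F$, $\phi=u^2$ and $U=P_{\alpha(s)}\phi$. Since $2u\Delta u=\Delta\phi-2|\nabla u|^2$,
$$\partial_sU=(\alpha'-1)\Delta U+2P_\alpha|\nabla u|^2=\frac12\Big[(\eta^2-1)\Delta U+P_\alpha\Big(\frac{|\nabla\phi|^2}\phi\Big)\Big].$$
Lemma 2.2 therefore gives
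$$\begin{aligned}\frac d{ds}\log U(\gamma(s),s)&\ge\frac{\eta^2}2|\nabla\log U|^2-|\nabla\log U|\,|\dot\gamma|-\frac{n(\eta-1)^2}{4\alpha}\\&\ge-\frac{|\dot\gamma|^2}{2\eta^2}-\frac n2\Big(\frac1{c-s}-\frac2{2c-s}\Big).\end{aligned}$$
The integral of the last line over $[0,a]$ is
$$-\frac{r(x)^2}{2(a+2b)}-\frac n2\log\frac{(2c-a)^2}{4c(c-a)},\qquad\text{and}\qquad \frac{(2c-a)^2}{4c(c-a)}=\frac{(a+b)^2}{a(a+2b)} .$$
Finally, $U(x,0)=(P_aF(x))^2$ and $U(o,a)=\int F^2d\nu_{a+b}$. ∎

Combining the proposition with Lemma 2.1 gives the key estimate.

**Proposition 2.4.** *For $t>0$ and $q\in(0,1)$, the operator $P_{(1-q)t}:L^2(\nu_t)\to L^2(\nu_{qt})$ is Hilbert–Schmidt, and*
$$\|P_{(1-q)t}\|_{HS}^2\le(1-q)^{-n}\,h_{qt}\Big(\frac{1+q}{1-q}\Big)\le(1-q)^{-n}.$$

*Proof.* Take $a=(1-q)t$ and $b=qt$. The kernel of $P_a$ with respect to $\nu_t$ is $k(x,y)=H_a(x,y)/H_t(o,y)$. By duality, (2.4) says that
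$$\int k(x,y)^2d\nu_t(y)\le(1-q^2)^{-\frac n2}\exp\Big(\frac{r(x)^2}{2(1+q)t}\Big).$$
For $\tau=\frac{1+q}{1-q}$, the exponent equals $(1-\frac1\tau)\frac{r(x)^2}{4b}$. Integrating against $\nu_b$ gives
$$\|P_a\|_{HS}^2\le(1-q^2)^{-\frac n2}\tau^{\frac n2}h_b(\tau)=(1-q)^{-n}h_b(\tau).$$
Now apply Lemma 2.1. ∎

## 3. Dimension estimates

We first convert Hilbert–Schmidt bounds at all scales into a bound on growth orders. Following Gram determinants across scales is an idea of [CM1, L]. Here we combine it with Weyl's majorization argument.

**Lemma 3.1.** *Let $T_j:E_j\to E_{j-1}$, $j\ge1$, be operators between Hilbert spaces with $\|T_j\|^2_{HS}\le B$, and write $T^J=T_1\cdots T_J$. Let $q\in(0,1)$ and $e_1\le\dots\le e_N$. Suppose that for all large $J$ there are $v_1,\dots,v_N\in E_J$ such that*

1. *$\|v_i\|^2\le q^{-J(e_i+o(1))}$ as $J\to\infty$;*
2. *$\|T^Jv_1\wedge\dots\wedge T^Jv_K\|\ge c$ for all $K\le N$, where $c>0$ is independent of $J$.*

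*Then $\sum_iq^{e_i}\le B$.*

*Proof.* Let $\sigma_1(T)\ge\sigma_2(T)\ge\cdots$ denote the singular values of $T$. Since $\|\wedge^KT\|=\prod_{i\le K}\sigma_i(T)$, Hadamard's inequality gives
$$c^2\le\prod_{j=1}^J\prod_{i\le K}\sigma_i(T_j)^2\cdot\prod_{i\le K}\|v_i\|^2 .$$
Set $y_i=\frac1J\sum_{j\le J}\log\sigma_i(T_j)^2$ and $x_i=e_i\log q$. Then $\sum_{i\le K}(y_i-x_i)\ge-o(1)$ for every $K\le N$.

The weights $e^{x_i}$ are positive and nonincreasing, so summation by parts gives $\sum_ie^{x_i}(y_i-x_i)\ge-o(1)$. Using the convexity of the exponential twice,
$$\sum_iq^{e_i}-o(1)\le\sum_ie^{x_i}(1+y_i-x_i)\le\sum_ie^{y_i}\le\frac1J\sum_{j\le J}\sum_i\sigma_i(T_j)^2\le B .$$
Let $J\to\infty$. ∎

Given $q$ and $t_0>0$, we set
$$t_j=t_0q^{-j},\qquad E_j=L^2(\nu_{t_j}),\qquad T_j=P_{t_j-t_{j-1}}. \tag{3.1}$$
By Proposition 2.4, we may take $B=(1-q)^{-n}$ in Lemma 3.1.

**Theorem 3.2 (=Theorem 1.3).** *Linearly independent ancient solutions of orders at most $d_1,\dots,d_N$ satisfy $\sum_iq^{d_i}\le(1-q)^{-n}$.*

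*Proof.* Arrange that $d_1\le\dots\le d_N$. By the maximum principle, $u_i(\cdot,t)=P_{t-s}u_i(\cdot,s)$ for $s<t$. So the space of linear relations among the functions $u_i(\cdot,-t)$ decreases as $t$ increases, and it is trivial for some $t=t_0\ge1$.

Use (3.1) with $v_i=u_i(\cdot,-t_J)$ and $e_i=d_i$. Condition 1 of Lemma 3.1 follows from (2.2). Condition 2 holds because the functions $T^Jv_i=u_i(\cdot,-t_0)$ are linearly independent and do not depend on $J$. ∎

For harmonic functions we must gain a factor $1-q^2$. On $\mathbb R^n$, a harmonic polynomial of degree $d$ generates caloric polynomials of degrees $d+2k$ for all $k\ge0$. On $M$ we cannot assume that global solutions with these orders exist. However, Lemma 3.1 allows us to construct them separately at each scale.

**Theorem 3.3 (=Theorem 1.1).** *Inequalities (1.2) and (1.3) hold.*

*Proof.* Fix an integer $L\ge0$. We apply Lemma 3.1 to (3.1) with $t_0=1$, using vectors indexed by pairs $(i,k)$ with $1\le i\le N$ and $0\le k\le L$. The exponents are $e_{i,k}=d_i+2k$. Write $t=t_J$ and $\rho=\sqrt t\,(\log t)^2$. Constants below are independent of $J$.

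*Step 1. Local caloric polynomials.* Choose a smooth domain $\Omega$ with $B(o,2\rho)\subset\Omega\subset B(o,3\rho)$. Let $\beta$ be the Busemann function of a ray from $o$. Then $|\beta|\le r$, $|\nabla\beta|=1$ a.e., and $\Delta\beta\ge0$ weakly. Hence $\Delta(\beta+3\rho)^2\ge2$ on $\Omega$. By the maximum principle,
$$\sup_\Omega|w|\le18\rho^2\sup_\Omega|\Delta w|\qquad\text{whenever } w|_{\partial\Omega}=0 .$$

Set $w_{i,0}=u_i$. For $k\ge1$, solve $\Delta w_{i,k}=w_{i,k-1}$ in $\Omega$ with zero boundary values. Then $|w_{i,k}|\le C\rho^{e_{i,k}}$ on $\Omega$. The functions
$$W_{i,k}(x,s)=\sum_{l=0}^k\frac{s^l}{l!}\,w_{i,k-l}(x)$$
solve the heat equation on $\Omega\times\mathbb R$. They satisfy $|W_{i,k}|\le C\rho^{e_{i,k}}$ for $-t\le s\le0$.

*Step 2. Global solutions.* Let $0\le\chi\le1$ be continuous, supported in $B(o,2\rho)$, and equal to $1$ on $B(o,\rho)$. Define
$$v_{i,k}=\chi\,W_{i,k}(\cdot,-t)\in E_J,\qquad V_{i,k}(\cdot,s)=P_{s+t}v_{i,k}.$$
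Then $\|v_{i,k}\|^2\le C\rho^{2e_{i,k}}=t^{e_{i,k}+o(1)}$, which is condition 1.

The function $\varphi=\sqrt{1+r^2/t}$ satisfies $|\nabla\varphi|^2\le1/t$ and, weakly, $\Delta\varphi\le n/t$. So
$$Z=\exp\big(\varphi+(n+1)(s+t)/t\big)$$
is a weak supersolution. It is at least $e^{(\log t)^2}$ on $\partial B(o,\rho)\times[-t,0]$. On $B(o,\rho)$, the difference $V_{i,k}-W_{i,k}$ vanishes at $s=-t$ and is bounded by $C\rho^{e_{i,k}}$. Therefore
$$|V_{i,k}-W_{i,k}|\le C\rho^{e_{i,k}}e^{-(\log t)^2}Z\qquad\text{on } B(o,\rho)\times[-t,0].$$
In particular, for every $A>0$,
$$|V_{i,k}-W_{i,k}|=O(t^{-A})\quad\text{on each fixed compact subset of } M\times[-1,0]. \tag{3.2}$$

*Step 3. Independence at the unit scale.* Since the $u_i$ are linearly independent, there are finite linear combinations $\ell_1,\dots,\ell_N$ of point evaluations with $\ell_j(u_i)=\delta_{ij}$. Fix distinct $s_0,\dots,s_L\in(-1,0)$. Choose numbers $c_{lp}$ such that
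$$\sum_pc_{lp}\,\Pi(s_p)=\Pi^{(l)}(0),\qquad 0\le l\le L,$$
for every polynomial $\Pi$ of degree at most $L$. By Proposition 2.3, the functionals
$$\Lambda_{j,l}(\phi)=\sum_pc_{lp}\,\ell_j(P_{1+s_p}\phi)$$
are bounded on $E_0=L^2(\nu_1)$. They do not depend on $J$.

We have $T^Jv_{i,k}=V_{i,k}(\cdot,-1)$, so (3.2) gives
$$\Lambda_{j,l}(T^Jv_{i,k})=\ell_j\big(\partial_s^lW_{i,k}(\cdot,0)\big)+O(t^{-A}).$$
The main term is $0$ if $l>k$, equals $\delta_{ij}$ if $l=k$, and is bounded by a fixed power of $t$ if $l<k$. The matrix of main terms is thus triangular with unit diagonal. Since $A$ is arbitrary, every principal minor of the matrix $\big(\Lambda_{j,l}(T^Jv_{i,k})\big)$ equals $1+o(1)$.

Each such minor is at most a fixed constant times the norm of the wedge product of the corresponding vectors $T^Jv_{i,k}$. This proves condition 2 for any ordering of the pairs.

*Step 4. Conclusion.* Lemma 3.1 now gives
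$$\sum_{i=1}^N\sum_{k=0}^Lq^{d_i+2k}\le(1-q)^{-n}.$$
Letting $L\to\infty$ proves (1.2). In particular, each $\mathcal H_d(M)$ is finite dimensional.

Choose a basis adapted to the filtration $\mathcal H_0\subset\mathcal H_1\subset\cdots$, and let $d_i$ be the least integer with $u_i\in\mathcal H_{d_i}$. Then
$$\sum_d\dim\mathcal H_d(M)\,q^d=(1-q)^{-1}\sum_iq^{d_i}.$$
So (1.3) follows from (1.2) and (1.1). ∎

**Remark 3.4.** If $M$ is not isometric to $\mathbb R^n$, then $\dim\mathcal H_1(M)\le n$ by Cheeger–Colding–Minicozzi [CCM]. The two power series in (1.3) are then different. Hence (1.3) is strict outside a discrete set of $q$.

**Cor. 3.5 (=Corollary 1.2).** *The two bounds of Corollary 1.2 hold.*

*Proof.* Put $k=n-1$ and $q=\frac d{d+k}$. Applying (1.2) to a basis of $\mathcal H_d(M)$ gives
$$\dim\mathcal H_d(M)\le(1+q)\frac{(d+k)^{d+k}}{d^dk^k}.$$
By (1.1),
$$\dim\mathcal H_d(\mathbb R^n)=\binom{d+k}k+\binom{d+k-1}k=(1+q)\binom{d+k}k .$$
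Stirling's inequalities give
$$\frac{(d+k)^{d+k}}{d^dk^k}\le e^{\frac16}\sqrt{\frac{2\pi dk}{d+k}}\binom{d+k}k\le3\sqrt{\min\{d,k\}}\binom{d+k}k. \tag{3.3}$$
This proves the first bound.

For the second, note that $\dim\mathcal H_d(\mathbb R^n)\sim 2d^{n-1}/(n-1)!$. If $\dim\mathcal H_d(M)\ge(1+\varepsilon)\dim\mathcal H_d(\mathbb R^n)$ for all large $d$, then (1.3) fails as $q\to1$. ∎

In the Kähler case there is a better pointwise estimate.

**Theorem 3.6 (=Theorem 1.4).** *Linearly independent holomorphic functions of orders at most $d_1,\dots,d_N$ satisfy $\sum_iq^{d_i}\le(1-q)^{-m}$.*

*Proof.* We use F.-Y. Wang's Harnack inequality [W]: under $Ric\ge0$, for $\phi\ge0$ and $p>1$,
$$(P_t\phi(x))^p\le\exp\Big(\frac{p\,r(x)^2}{4(p-1)t}\Big)\int\phi^p\,d\nu_t .$$
Let $F$ be holomorphic of polynomial growth. Then $\phi=|F|^{2/p}$ is subharmonic, so $\phi\le P_t\phi$. Letting $p\to\infty$ gives
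$$|F(x)|^2\le e^{r(x)^2/4t}\int|F|^2d\nu_t. \tag{3.4}$$

Let $t_j=q^{-j}$, and let $E_j$ be the span of the $F_i$ with the norm of $L^2(\nu_{t_j})$. Let $T_j:E_j\to E_{j-1}$ be the identity. For an orthonormal basis $\{G_i\}$ of $E_j$, (3.4) implies $\sum_i|G_i|^2\le e^{r^2/4t_j}$. By Lemma 2.1 with $n=2m$,
$$\|T_j\|_{HS}^2\le\int e^{r^2/4t_j}d\nu_{qt_j}\le(1-q)^{-m}.$$
Order the $d_i$ increasingly, and apply Lemma 3.1 with $v_i=F_i$ and $e_i=d_i$, using (2.2). ∎

**Remark 3.7.** By (3.3), the spaces of ancient solutions and of holomorphic functions of integer order at most $d\ge 1$ have dimensions at most
$$3\sqrt{\min\{d,n\}}\binom{d+n}n\qquad\text{and}\qquad3\sqrt{\min\{d,m\}}\binom{d+m}m,$$
respectively. The binomial coefficients are the Euclidean dimensions.

## 4. Heat trace of Ricci shrinkers

Now let $(M^n,g,f)$ be a Ricci shrinker normalized by (1.4). Recall that $R\ge0$, and that $R\equiv0$ only on the Gaussian soliton. We need two known results.

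**Lemma 4.1** ([WW, Proposition 2.6]). *The function $h$ in (1.5) satisfies*
$$h'(\tau)=(4\pi)^{-\frac n2}\tau^{-\frac n2-2}(1-\tau)\int Re^{-f/\tau}dV .$$

**Lemma 4.2** ([LW2, Theorem 1]). *For every $\kappa>0$ and every compactly supported $\phi\in W^{1,2}$ with $\int\phi^2dV=1$,*
$$\int\phi^2\log\phi^2\,dV\le\kappa\int(4|\nabla\phi|^2+R\phi^2)\,dV-\boldsymbol\mu-n-\frac n2\log(4\pi\kappa).$$

Let $d\nu=e^{-\boldsymbol\mu}(4\pi)^{-n/2}e^{-f}dV$, and let $K_T$ be the kernel of $e^{T\Delta_f}$ with respect to $\nu$. The next estimate replaces Proposition 2.3. Its proof is the method of Gross [G], with a time-dependent weight as in Davies [Da].

**Proposition 4.3.** *For $T>0$ and $q=e^{-T/2}$,*
$$K_T(x,y)\le(1-q^2)^{-\frac n2}\exp\Big(\frac q{1+q}\big(f(x)+f(y)\big)\Big).$$

*Proof.* By exhaustion, it suffices to treat the Dirichlet kernel of a smooth bounded domain, or of $M$ itself if $M$ is compact. Let $u$ solve $\partial_tu=\Delta_fu$ there, with nonzero, nonnegative, smooth, compactly supported initial data.

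Let $a(t)$ solve $a'=-a(1-a)$ with $a(0)=\frac1{1+q}$. Then $a(T)=\frac q{1+q}$. By (1.4), the function $w=e^{-af}u$ satisfies
$$\partial_tw=\Delta w+(2a-1)\langle\nabla f,\nabla w\rangle+\Big(\frac{na}2-a^2R\Big)w .$$
Set
$$\delta=\frac{1-q}{1+q},\qquad z=\frac{a-a(T)}\delta,\qquad p=\frac1z .$$
Then $p$ increases from $1$ to $\infty$ on $[0,T]$. Let $\phi=(w/\|w\|_p)^{p/2}$, where norms are taken with respect to $dV$. For $0<t<T$, we have $\phi\in W^{1,2}_0$.

Integrating by parts and using $\Delta f=\frac n2-R$, we obtain
$$\begin{aligned}\frac d{dt}\log\|w\|_p={}&-z'\int\phi^2\log\phi^2-z(1-z)\int(4|\nabla\phi|^2+R\phi^2)\\&-(a-z)^2\int R\phi^2+\frac n2\big(a+z(1-2a)\big).\end{aligned}$$
The third term is nonpositive. Apply Lemma 4.2 with
$$\kappa=\frac{z(1-z)}{-z'}=\frac{\delta z(1-z)}{a(1-a)} .$$
Since $(\log(1-a))'=a$ and $(\log (a(1-a)))'=2a-1$, the result can be written as
$$\frac d{dt}\log\|w\|_p\le z'\Big(\boldsymbol\mu+n+\frac n2\log\big(4\pi\delta z(1-z)\big)\Big)+\frac n2\frac d{dt}\Big(\log(1-a)-z\log\big(a(1-a)\big)\Big).$$

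Integrate over $[0,T]$ and use $\int_0^1\log(z(1-z))\,dz=-2$. The first term contributes $-\boldsymbol\mu-\frac n2\log(4\pi\delta)$, and the second contributes $-n\log(1+q)$. Therefore
$$\|w(T)\|_\infty\le e^{-\boldsymbol\mu}\big(4\pi(1-q^2)\big)^{-\frac n2}\|w(0)\|_1 .$$
In terms of $u$, this reads
$$u(x,T)\le(1-q^2)^{-\frac n2}e^{\frac q{1+q}f(x)}\int u(\cdot,0)\,e^{\frac q{1+q}f}d\nu .$$
This is the asserted kernel bound. ∎

**Theorem 4.4 (=Theorem 1.5).** *With $q=e^{-T/2}$ and $\tau=\frac{1+q}{1-q}$,*
$$\sum_ie^{-\lambda_iT}\le(1-q)^{-n}\frac{h(\tau)}{h(1)}\le(1-q)^{-n}.$$
*The sum equals $(1-q)^{-n}$ if and only if the shrinker is Gaussian.*

*Proof.* By Proposition 4.3 and $h(1)=e^{\boldsymbol\mu}$,
$$\int K_T(x,x)\,d\nu\le(1-q^2)^{-\frac n2}e^{-\boldsymbol\mu}(4\pi)^{-\frac n2}\int e^{-f/\tau}dV=(1-q)^{-n}\frac{h(\tau)}{h(1)} .$$
So $e^{T\Delta_f}$ is of trace class, and the left side equals $\sum_ie^{-\lambda_iT}$. By Lemma 4.1, $h(\tau)<h(1)$ unless $R\equiv0$, that is, unless the shrinker is Gaussian.

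On the Gaussian soliton, the eigenvalue $k/2$ has multiplicity $\binom{n+k-1}k$. The trace is then exactly $(1-q)^{-n}$. ∎

**Remark 4.5.** By (3.3), for every integer $d\ge1$, a Ricci shrinker has at most $3\sqrt{\min\{d,n\}}\binom{d+n}n$ eigenvalues in $[0,d/2]$.
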